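\documentclass[a4paper,11pt]{amsart}
\usepackage{fullpage,amssymb,amsmath,hyperref}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\newtheorem*{thmA1}{Theorem A1}
\newtheorem*{thmA2}{Theorem A2}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\renewcommand{\thepart}{\Alph{part}}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cD}{\mathcal D}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\GL}{\mathrm{GL}_3\C}
\newcommand{\SL}{\mathrm{SL}_3\C}
\newcommand{\PGL}{\mathrm{PGL}_3\C}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tr}{Tr}
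\DeclareMathOperator{\Aut}{Aut}

\begin{document}
\title{Algebraic isomonodromic deformations of rank three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Algebraic universal isomonodromic deformations correspond to finite orbits of the mapping class group on character varieties. These orbits are known in rank two. We classify the finite orbits of irreducible rank three representations on all surfaces of positive genus. In genus at least two, the image is always finite. In genus one, the remaining orbits are either monomial, of two explicit kinds, or come from algebraic solutions of Painlev\'e~VI through triples of reflections. We also prove that, away from the thrice-punctured sphere, Zariski dense finite orbits in $\SL$ with quasi-unipotent local monodromy are integral and of geometric origin. This second result includes genus zero.
\end{abstract}

\maketitle
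\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\textbf{Finite orbits. }
Consider an oriented surface of genus $g$ with $n$ punctures, where $2g-2+n>0$. Its fundamental group is
\[\Lambda_{g,n}=\langle \alpha_1,\beta_1,\dots,\alpha_g,\beta_g,\gamma_1,\dots,\gamma_n\mid[\alpha_1,\beta_1]\cdots[\alpha_g,\beta_g]\gamma_1\cdots\gamma_n=1\rangle .\]
The pure mapping class group $\Gamma_{g,n}$ acts on conjugacy classes $[\rho]$ of representations of $\Lambda_{g,n}$. We say that $\rho$ \emph{has finite orbit} if $\Gamma_{g,n}\cdot[\rho]$ is finite. Cousin and Heu \cite[Th.~A]{CH} proved that a mild logarithmic connection with semisimple monodromy $\rho$ has an algebraic universal isomonodromic deformation if and only if $\rho$ has finite orbit. The search for algebraic solutions of the isomonodromy equations is thus the search for finite orbits.

For $\rho\in\Hom(\Lambda_{g,n},\GL)$, we write $\bar\rho$ for the associated projective representation. We call $\rho$ \emph{dense} if the image of $\bar\rho$ is Zariski dense in $\PGL$. The $j$-th puncture is \emph{essential} if $\bar\rho(\gamma_j)\neq1$. A complex structure on the surface is denoted by $(X,D)$, where $D$ is the divisor of punctures, and we put $X^\circ=X\setminus D$.
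\vspace{.3cm}

\textbf{Earlier work. }
In rank two and positive genus, finite orbits were classified by Cousin and Heu \cite[Th.~B]{CH} in the reducible case, and by Biswas, Gupta, Mj and Whang \cite{BGMW} in the semisimple case. For rank two and genus zero, see \cite{LT,LLL,BM}. Landesman and Litt \cite{LL} showed that a representation of rank $r<\sqrt{g+1}$ with finite orbit has finite image. This settles rank three for $g\geq9$. Recently, Bronstein, Le Fils and Maret \cite{BLM} classified the orbits of cardinality one among representations in $\mathrm{PU}(2,1)$.

We prove two results on arbitrary finite orbits in rank three. Theorem~\ref{thA} classifies them for $g>0$. Theorem~\ref{thB} concerns their geometric origin and also covers $g=0$.

\renewcommand\thesubsection{\thesection.\Alph{subsection}}
\subsection{Classification in positive genus}
Two constructions on the torus enter the statement.
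\vspace{.3cm}

\textbf{Triples of reflections. }
A \emph{reflection} is a conjugate of $\mathrm{diag}(-1,1,1)$ in $\GL$. The generators of the braid group $B_3$ act on triples $\mathbf r=(r_1,r_2,r_3)$ of reflections by
\[\mathbf r\mapsto(r_1r_2r_1^{-1},r_1,r_3),\qquad\mathbf r\mapsto(r_1,r_2r_3r_2^{-1},r_2).\]
Put $c=r_1r_2r_3$. Since $[r_1r_2,r_3r_2]=c^2$, we obtain representations $\rho^m_{\mathbf r}$ of $\Lambda_{1,m}$, for $m=1,2$, by setting
\[\rho^m_{\mathbf r}(\alpha_1)=r_1r_2,\qquad\rho^m_{\mathbf r}(\beta_1)=r_3r_2,\qquad\rho^1_{\mathbf r}(\gamma_1)=c^{-2},\qquad\rho^2_{\mathbf r}(\gamma_1)=\rho^2_{\mathbf r}(\gamma_2)=c^{-1}.\]

\textbf{Monomial representations. }
Let $\varphi:Y\to X$ be a connected triple cover, unramified over $X^\circ$, and let $Y^\circ=\varphi^{-1}(X^\circ)$. A character $\lambda$ of $\pi_1(Y^\circ)$ induces a rank three representation of $\Lambda_{g,n}$. Suppose that $g=1$ and that $\varphi$ has exactly two branch points $p_1,p_2$, both simple. Write $\varphi^*p_i=2v_i+w_i$. Then there is a function $f$ on $Y$ with divisor $v_1+v_2-w_1-w_2$ (Lemma~\ref{lemf}).

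\begin{bigthm}\label{thA}
Let $g>0$ and let $\rho\in\Hom(\Lambda_{g,n},\GL)$ be irreducible. Then $\rho$ has finite orbit if and only if one of the following holds.
\begin{enumerate}
\item\label{c1} The image of $\rho$ is finite.
\item\label{c2} We have $g=1$, the character $\det\rho$ has finite image, and $\rho$ is induced from a character $\lambda$ of a triple cover $\varphi$ such that either
\begin{enumerate}
\item[(a)] $\varphi$ is unramified over all of $X$, or
\item[(b)] $\varphi$ has exactly two branch points, both simple, and a positive power of $\lambda$ is the pull-back by $f$ of a character of $\pi_1(\C^*)$.
\end{enumerate}
\item\label{c3} We have $g=1$, the character $\det\rho$ has finite image, and $\rho$ is dense with $m\in\{1,2\}$ essential punctures. After filling in the other punctures, $[\bar\rho]\in\Gamma_{1,m}\cdot[\bar\rho^m_{\mathbf r}]$ for a triple of reflections $\mathbf r$ whose conjugacy class has finite $B_3$-orbit.
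\end{enumerate}
\end{bigthm}

\begin{rem}
The triples in (\ref{c3}) are known. Boalch \cite{Boa} identified the braid action on triples of pseudo-reflections in $\GL$ with the monodromy of Painlev\'e~VI. Reflections correspond to the case of three equal exponents, and the finite orbits are listed by Lisovyy and Tykhyy \cite{LT}. The Burau fixed points of \cite{BLM} belong to case (\ref{c3}) with $m=1$.
\end{rem}

\begin{rem}
A semisimple representation has finite orbit if and only if its irreducible summands do. Together with \cite{CH,BGMW}, Theorem~\ref{thA} therefore describes all finite orbits on the $\GL$-character variety for $g>0$. We do not treat non-semisimple representations.
\end{rem}

\subsection{Geometric origin}
Whether finite orbits come from algebraic geometry is a central question in the subject; see \cite{LLL,Litt}. On the thrice-punctured sphere every representation has finite orbit, so this surface has to be excluded.

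\begin{bigthm}\label{thB}
Let $\rho\in\Hom(\Lambda_{g,n},\SL)$ be dense with finite orbit. Assume that all punctures are essential, and that $g>0$ or $n\geq4$. If all $\rho(\gamma_j)$ are quasi-unipotent, then the traces of $\rho$ are algebraic integers, and for every complex structure $(X,D)$ one of the following holds.
\begin{enumerate}
\item The local system $\rho$ is a direct summand of $R^1\pi_*\C$ for an abelian scheme $\pi$ over $X^\circ$.
\item We have $g=0$, and $\bar\rho$ is the pull-back, by a rational function, of the projective monodromy of a third order hypergeometric equation with rational exponents.
\end{enumerate}
In both cases $\rho$ is of geometric origin. Without the assumption on the $\rho(\gamma_j)$, the representation $\rho$ lies in an irreducible algebraic family of such finite orbits whose quasi-unipotent members are Zariski dense.
\end{bigthm}

We do not obtain a list of the finite orbits in genus zero.

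The plan of the proofs goes back to Corlette and Simpson \cite{CS}, and to Langer and Simpson \cite{LS}, who showed that rigid integral rank three local systems on projective varieties are of geometric origin. Here neither rigidity nor integrality is assumed. We extend $\rho$ to a versal family of curves, and we use the Kodaira--Spencer relation of Landesman and Litt (Section~\ref{secKS}). Applied to harmonic maps into buildings, it gives integrality, and hence a variation of Hodge structure (Section~\ref{secHodge}). Applied to the Higgs field, it excludes $g\geq2$. For $g=1$, it shows that the period map of the fibres has the same image along a hypersurface of the moduli space. This yields a factorization through a curve (Section~\ref{secFact}), which we analyse by a Riemann--Hurwitz count in the style of \cite{Dor,Dia}. The dense and monomial cases of Theorem~\ref{thA} are Theorems A1 and A2.

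\renewcommand\thesubsection{\thesection.\arabic{subsection}}

\part{Hodge theory}

\section{Local systems on a versal family}\label{secKS}
In this section we fix the setting and derive the constraint that versality imposes on vector valued $1$-forms. We assume $n\geq1$ and write $\Lambda=\Lambda_{g,n}$.

\subsection{Extension to the total space}\label{secSetup}
Let $\rho\in\Hom(\Lambda,\GL)$ be irreducible with finite orbit, and let $(X,D)$ be any complex structure. By \cite[Th.~A, A1, A2 and their proofs]{CH}, there is an algebraic family $(\cX\to S,\cD)$ of $n$-pointed curves with the following properties. We put $\cX^\circ=\cX\setminus\cD$.
\begin{itemize}
\item The base $S$ is smooth, irreducible and quasi-projective, and $(X,D)$ is a fibre.
\item The Kodaira--Spencer map $T_sS\to H^1(X_s,T_{X_s}(-D_s))$ is bijective for all $s\in S$.
\item The image $\Gamma'$ of $\pi_1(S)$ in $\Gamma_{g,n}$ has finite index.
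\item The representation $\rho$ extends to a representation $\varrho$ of $\pi_1(\cX^\circ)$.
\end{itemize}
The restriction to $\Lambda$ of any representation of $\pi_1(\cX^\circ)$ has its class fixed by $\Gamma'$, so it has finite orbit. If $\rho$ takes values in $\SL$, then $\det\varrho$ is a character of $\pi_1(S)$. This character has a cube root on a finite \'etale cover of $S$, so we may assume that $\varrho$ takes values in $\SL$.

Let $\cU\subset\Hom(\pi_1(\cX^\circ),\SL)$ be the set of those $\varrho$ for which $\rho=\varrho|_\Lambda$ is dense and, if $g\leq1$, has only essential punctures. Let $\cQ\subset\cU$ be the subset where all $\rho(\gamma_j)$ are quasi-unipotent. Both sets are stable under $\Aut(\C)$ and under duality. \emph{Whenever $g=0$, we assume $n\geq4$.}

\begin{lem}[Density]\label{lemdens}
The set $\cU$ is Zariski open, and $\cQ$ is Zariski dense in $\cU$.
\end{lem}
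\begin{proof}
Irreducibility of $\mathrm{Ad}\,\rho$ is an open condition. If it holds and $\rho$ is not dense, then $\rho$ has finite image, and every normal abelian subgroup of the image is central. By Jordan's theorem the order of the image is then bounded, which is a closed condition. Hence $\cU$ is open. By Esnault and Kerz \cite{EK}, the representations with quasi-unipotent monodromy at infinity are Zariski dense in $\Hom(\pi_1(\cX^\circ),\SL)$. The $\gamma_j$ are among the loops at infinity.
\end{proof}

\subsection{The Kodaira--Spencer relation}
Let $(X,D)$ be the fibre over some $s\in S$, with canonical bundle $K$. The bundle $\cT:=T_{\cX}(-\log\cD)|_X$ fits into an exact sequence
\begin{equation}\label{eqT}
0\longrightarrow T_X(-D)\longrightarrow\cT\longrightarrow T_sS\otimes\cO_X\longrightarrow0,
\end{equation}
whose connecting map is the Kodaira--Spencer isomorphism. The first assertion below is the mechanism used in \cite{LL}.

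\begin{lem}[Kodaira--Spencer relation]\label{lemKS}
Let $W$ be a vector bundle on $X$, and let $\omega\in H^0(W\otimes K(D))$ be the restriction to $T_X(-D)$ of a morphism $\cT\to W$. Then $\langle\omega,\eta\rangle=0$ for every $\eta\in H^0(W^\vee\otimes K)$. If $\omega\neq0$, then moreover the following hold.
\begin{enumerate}
\item[(a)] If $W$ has rank one, then $H^1(W)=0$. In particular $\deg W\geq g-1$.
\item[(b)] If $W$ has rank two and $A\subset W$ is the line subbundle spanned by $\omega$, then
\[h^0(W/A)=h^0(W)+g-1-\deg A.\]
\item[(c)] If in (b) we have $g\geq1$, $\deg W<0$ and $\deg A<0$, then $g=1$, $\deg W=\deg A=-1$ and $W/A\simeq\cO_X$.
\end{enumerate}
\end{lem}
\begin{proof}
The push-out of \eqref{eqT} by $\omega$ splits, so $\omega:H^1(T_X(-D))\to H^1(W)$ is zero. The first assertion is the Serre dual statement, and (a) follows at once. In (b), every section of $W^\vee\otimes K$ kills $A$. Hence $h^1(W)=h^1(W/A)$, and Riemann--Roch gives the formula.

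In (c), the formula gives $h^0(W/A)\geq g-1-\deg A>0$. On a curve of positive genus, a line bundle of degree $d\geq0$ has at most $d+1$ independent sections, with equality only if it is trivial. Thus
\[g-1-\deg A\leq h^0(W/A)\leq\deg W-\deg A+1\leq-\deg A.\]
All these inequalities are equalities, which proves (c).
\end{proof}

\section{Integrality and Hodge structures}\label{secHodge}
We show that the elements of $\cQ$ are integral on $\Lambda$, and we deduce that they underlie variations of Hodge structure. We then determine the possible Hodge numbers for $g>0$.

\subsection{Integrality}
We use the following result of Brotbek, Daskalopoulos, Deng and Mese \cite[Th.~A and proof of Th.~B]{BDDM}, which extends \cite{GS} to quasi-projective varieties. Let $k$ be a $p$-adic field and let $\varrho:\pi_1(\cX^\circ)\to\mathrm{SL}_3(k)$ be Zariski dense. Then there is an equivariant, locally Lipschitz, pluriharmonic map $u$ from the universal cover of $\cX^\circ$ to the building of $\mathrm{SL}_3(k)$, with these properties.
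\begin{itemize}
\item Outside a closed set of Hausdorff codimension at least two, $u$ locally takes values in an apartment $\{x_1+x_2+x_3=0\}\subset\R^3$. The forms $\omega_i=\partial(x_i\circ u)$ are holomorphic and well defined up to permutation.
\item This multivalued form has at most logarithmic poles at infinity. Thus the elementary symmetric functions of the $\omega_i$ extend to sections $a_j$ of $\mathrm{Sym}^j\,\Omega^1_{\cX}(\log\cD)$, for $j=2,3$.
\item The energy of $u$ is finite near each point of $\cD$ where the local monodromy is quasi-unipotent.
\end{itemize}

\begin{prop}[Integrality]\label{propint}
If $\varrho\in\cQ$, then the traces of $\rho=\varrho|_\Lambda$ are algebraic integers.
\end{prop}
\begin{proof}
Suppose that some trace $t$ is not an algebraic integer. The matrix entries of $\varrho$ generate a finitely generated field, which embeds in a $p$-adic field $k$ in such a way that $|t|>1$. Then $\rho(\Lambda)$ fixes no point of the building. Let $u$ and $\omega_i$ be as above. For almost every fibre $X$, the restrictions of the $\omega_i$ to $X$ are square integrable, by Fubini's theorem. They are not all zero, since otherwise $u$ would be constant on the universal cover of $X^\circ$. Fix such a fibre.

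\emph{First step: the spectral cover is cyclic.}
Put $V=\{x_1+x_2+x_3=0\}\subset\C^3$, with its standard quadratic form. The $\omega_i$ are three linear forms on $\cT$, defined up to permutation. They become single valued on a minimal Galois cover $\varphi:Y\to X$, with group $G\subset\mathfrak S_3$. They are regular there, being the roots of a monic polynomial with regular coefficients. They therefore define a morphism
\[\cT\longrightarrow W:=(\varphi_*\cO_Y\otimes V)^G.\]
Its restriction $\omega$ to $T_X(-D)$ is an equivariant $V$-valued $1$-form on $Y$. This form is square integrable, hence holomorphic. By duality for $\varphi$, we have $H^0(W^\vee\otimes K)=H^0(Y,K_Y\otimes V)^G$. So we may take $\eta=\omega$ in Lemma~\ref{lemKS}, and we find that $\omega$ takes values in one of the two isotropic lines $\ell\subset V$. Transpositions exchange these lines, so $G\subset\Z/3\Z$. The line bundle $N=(\varphi_*\cO_Y\otimes\ell)^G$ is a direct summand of $W$ containing $\omega$. By Lemma~\ref{lemKS}(a), we have $\deg N\geq g-1$.

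\emph{Second step: $g=0$ and $Y$ is an elliptic curve.}
If $G$ is trivial, then $N=\cO_X$, so $H^1(\cO_X)=0$ and $Y=X$ has no holomorphic $1$-form. Hence $G=\Z/3\Z$. Each branch point contributes $-\frac13$ or $-\frac23$ to $\deg N$. If there is none, then $g=1$ and $G$ acts on $Y$ by translations, so it acts trivially on holomorphic forms. This contradicts the equivariance of $\omega$. Therefore $\deg N=-1$, $g=0$, and there are at most three branch points. As $Y$ carries a holomorphic form, there are exactly three, and $Y$ is elliptic. The cubic differential $a_3|_X$ has double poles at these three points, so they are punctures. We may assume that they are $p_1,p_2,p_3$ for a set of fibres of positive measure.

\emph{Third step: the fourth puncture is not essential.}
Write $\cX=\PP^1\times S$, with a coordinate $x$ on $\PP^1$ for which $p_1,p_2,p_3$ are $0,1,\infty$. The positions $t_4,\dots,t_n$ of the other punctures are \'etale coordinates on $S$. Let $\xi_j=\partial/\partial t_j$. Along $X$, this is a section of $\cT$ away from $p_j$, and $\xi_j+\partial_x$ is a section of $\cT$ near $p_j$. Since $\omega$ is holomorphic and $\varphi$ is unramified over $p_j$, the image of $\xi_j$ in $W$ is a global section. But $H^0(W)=V^G=0$. Hence $a_2(\xi_j)$ and $a_3(\xi_j)$ vanish on a set of positive measure, and so identically. It follows that $u$ is locally constant along the fibres of $x:\cX^\circ\to\PP^1$.

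A general fibre of $x$ is a Zariski open subset of $S$, so it is connected. The image $H$ of its fundamental group is therefore normal in $\pi_1(\cX^\circ)$. The group $H$ contains a conjugate of $\gamma_4$, namely a loop of $t_4$ around $x$. So $\varrho(H)$ is a non-central normal subgroup of a Zariski dense group, and it is Zariski dense itself. Its fixed set in the building is non-empty and convex. This set is bounded, for otherwise $\varrho(H)$ would fix a point at infinity and lie in a parabolic subgroup. It is also invariant under the image of $\varrho$. Hence that image is bounded, contradicting $|t|>1$.
\end{proof}

\subsection{Variations of Hodge structure}
The next argument is Simpson's circle action \cite{Sim92,CS}, with integrality playing the role of rigidity.

\begin{prop}\label{propvhs}
Every $\varrho\in\cQ$ underlies a polarized complex variation of Hodge structure. For some $\Aut(\C)$-conjugate of $\varrho$, the Hodge decomposition is non-trivial.
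\end{prop}
\begin{proof}
An irreducible flat bundle on a smooth quasi-projective variety has a tame, pure imaginary pluriharmonic metric $h$, unique up to a scalar \cite[Ch.~25]{Moc}. Write $\nabla=\nabla_h+\theta+\theta^*$ for $\varrho$. For $|t|=1$, the connection $\nabla_t=\nabla_h+t\theta+\bar t\theta^*$ is flat, and its monodromy $\varrho_t$ takes values in $\SL$ and is continuous in $t$.

On each fibre, the eigenvalues of the $\rho(\gamma_j)$ have modulus one. By the local description in \cite{Sim90}, the residues of $\theta$ are then nilpotent. So $h$ is tame and pure imaginary for $\nabla_t$ on each fibre, and the eigenvalues of $\varrho_t(\gamma_j)$ do not depend on $t$. Thus $\varrho_t\in\cQ$ for $t$ near $1$. By Proposition~\ref{propint} and continuity, the character of $\varrho_t|_\Lambda$ is constant. Hence $\varrho_t$ is a twist of $\varrho$ by an element of the finite group $\Hom(\pi_1(S),\mu_3)$, and $\varrho_t\simeq\varrho$ by continuity.

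Take such a $t$ that is not a root of unity, and an isomorphism $\psi$ from $\nabla$ to $\nabla_t$ with determinant one. By uniqueness of the metric on each fibre, $\psi$ is unitary. So $\psi$ is $\nabla_h$-parallel and $\psi\theta\psi^{-1}=t\theta$. The eigenspaces of $\psi$ form a Hodge decomposition.

The traces of $\rho$ lie in the ring of integers of a number field. If all conjugates of $\rho$ were unitary, there would be only finitely many traces. Then $\rho$ would have finite image, by Burnside's theorem.
\end{proof}

Let $E^p$ be the Hodge bundles, so that $\theta$ maps $E^p$ to $E^{p-1}\otimes\Omega^1$. As $\rho$ is irreducible, each component of $\theta$ between consecutive Hodge bundles is non-zero on every fibre. The \emph{type} of $\varrho$ is the list of ranks, starting with the largest $p$. It is one of $(3)$, $(1,2)$, $(2,1)$, $(1,1,1)$. Duality exchanges $(1,2)$ and $(2,1)$.

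On a fibre $X$, the $E^p$ extend to parabolic bundles $E^p_*$, and $(\bigoplus E^p_*,\theta)$ is a stable parabolic Higgs bundle of degree zero \cite{Sim90}. We take the weights in $[0,1)$. The underlying bundle $F_0$ of a parabolic bundle $F_*$ then contains the bounded sections, and its degree is at most the parabolic degree. By the Schwarz lemma for period maps \cite{GSd}, $\theta(\xi)$ is bounded for every logarithmic vector field $\xi$ on $\cX$. Hence $\theta$ induces morphisms
\begin{equation}\label{eqtheta}
\cT\longrightarrow\mathcal Hom(E^p_*,E^{p-1}_*)_0.
\end{equation}

\begin{prop}[Hodge types in positive genus]\label{proptype}
Let $g>0$, and let $\varrho\in\cQ$ be of type other than $(3)$. Then $g=1$ and the type is $(1,2)$ or $(2,1)$. In type $(1,2)$, let $W$ be the target of \eqref{eqtheta} on any fibre, and let $A$ be the line subbundle spanned by $\theta|_X$. Then $\deg A=-1$ and $W/A\simeq\cO_X$.
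\end{prop}
\begin{proof}
By stability, the top Hodge bundle has positive parabolic degree, and every subbundle of the bottom one has negative parabolic degree. In type $(1,1,1)$, one of the two line bundles in \eqref{eqtheta} therefore has negative degree. This contradicts Lemma~\ref{lemKS}(a). In type $(1,2)$, both $W$ and $A$ have negative degree, and Lemma~\ref{lemKS}(c) applies.
\end{proof}

\section{Factorization through a curve}\label{secFact}
In this section $g\leq1$, and $\varrho\in\cQ$ has type $(1,2)$ or $(1,1,1)$. We study the case where many fibres have the same image in the period domain.

\subsection{Stationary subfamilies}
Let $\Omega$ be the period domain, on which $\mathrm{PU}(2,1)$ acts properly. Let $B\subset S$ be a small ball, so that $\pi_1(\cX^\circ|_B)=\Lambda$. The period map $P$ is a $\bar\rho$-equivariant holomorphic map from the universal cover of $\cX^\circ|_B$ to $\Omega$. It is non-constant on each fibre. We call a submanifold $S'\subset B$ \emph{stationary} if there is one germ of curve in $\Omega$ that is the image of a germ of $P|_{\widetilde X^\circ_s}$ for every $s\in S'$.

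\begin{prop}[Factorization]\label{propfact}
Let $S'$ be stationary. There are a compact Riemann surface $C$, a finite set $Z\subset C$ and a representation $\sigma:\pi_1(C\setminus Z)\to\PGL$ with the following property. For every $s\in S'$, there is a finite map $\varphi_s:X_s\to C$ such that $\bar\rho=\varphi_s^*\sigma$.
\end{prop}
\begin{proof}
The irreducible germs of analytic curves in $\Omega$ form a Riemann surface, with charts given by their normalizations. Let $\widetilde C$ be the connected component containing the common germ. For $s\in S'$, the period map lifts to an equivariant holomorphic map $\widetilde X_s^\circ\to\widetilde C$. In particular $\Pi=\bar\rho(\Lambda)$ acts on $\widetilde C$. The map $\widetilde C\to\Omega$ is horizontal, so $\widetilde C$ is hyperbolic \cite{GSd}.

The top Hodge line describes a curve in $\PP^2$ that lies in no line, because $\rho$ is irreducible. Hence an element of $\mathrm{PU}(2,1)$ is determined by its effect on $\widetilde C$. Let $H$ be the closure of $\Pi$ in $\Aut(\widetilde C)$. It is a Lie group of dimension at most three. Since the action on $\Omega$ is proper, every element of $H$ is induced by an element of $\mathrm{PU}(2,1)$, and this defines a continuous injection $H\to\mathrm{PU}(2,1)$. The complex span of the Lie algebra of $H$ is a proper $\Pi$-invariant subspace of $\mathfrak{sl}_3\C$. It is zero, as $\Pi$ is Zariski dense. So $\Pi$ acts properly discontinuously on $\widetilde C$.

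By Selberg's lemma, $\Pi$ has a torsion-free subgroup $\Pi'$ of finite index. The hyperbolic surface $\widetilde C/\Pi'$ receives a non-constant holomorphic map from a finite cover of $X_s^\circ$. By the big Picard theorem for hyperbolic targets \cite{Oht}, it has finite type and the map extends to the compactifications. The same then holds for $X_s^\circ\to\widetilde C/\Pi$. We take for $C$ the compactification of $\widetilde C/\Pi$, and for $\sigma$ the monodromy of $\widetilde C\to\widetilde C/\Pi$.
\end{proof}

\subsection{Counting branch points}\label{secCount}
For $c\in C$, let $m_c\in\{1,2,\dots,\infty\}$ be the order of the local monodromy of $\sigma$. We may assume $Z=\{c\mid m_c>1\}$. Put $k=\operatorname{card}Z$, and let $h$ be the genus of $C$. Non-hyperbolic orbifold groups are virtually abelian, so density gives
\begin{equation}\label{eqhyp}
\textstyle\sum_{c\in Z}1/m_c<2h-2+k.
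\end{equation}

Fix $s\in S'$. Let $d$ be the degree of $\varphi_s$, and let $b$ be the number of its branch values outside $Z$. All punctures are essential, so they lie over $Z$. Over $c\in Z$, let there be $n_c$ punctures and $a_c$ other points. At each of the latter, the ramification index is a multiple of $m_c$. Hence
\begin{equation}\label{eqdeg}
d\geq n_c+m_ca_c,
\end{equation}
where $a_c=0$ if $m_c=\infty$, and we read $\infty\cdot0$ as $0$.

\begin{lem}\label{lemcount}
For every $s\in S'$, we have $b\leq2g-3+n$. If $\dim S'\geq2g-3+n\geq1$, then $C=\PP^1$, and for some $s\in S'$ we have
\begin{equation}\label{eqcount}
\sum_{c\in Z}a_c\geq d(k-2)-1\qquad\text{and}\qquad n+\sum_{c\in Z}(m_c-2)a_c\leq\sum_{c\in Z}(d-2a_c)\leq2-d(k-4).
\end{equation}
\end{lem}
\begin{proof}
The Riemann--Hurwitz formula gives
\[\textstyle\sum_{c\in Z}a_c\geq d(2h-2+k)-(2g-2+n)+b.\]
Since $a_c\leq d/m_c$, the first claim follows from \eqref{eqhyp}. Given $(C,Z)$, the pointed curve $(X_s,D_s)$ is determined by the $b$ branch values and by countably many discrete choices. So $b\geq\dim S'$ for very general $s\in S'$. Under the hypothesis, $b=2g-3+n\geq1$ for such $s$. A ramified map from a curve of genus at most one has a rational target, so $h=0$. This gives the first inequality in \eqref{eqcount}. The others follow from it and from \eqref{eqdeg}.
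\end{proof}

\part{Classification}

\section{Dense representations}
We first compare the action of $\Gamma_{1,m}$ on $\rho^m_{\mathbf r}$ with the braid action on $\mathbf r$. We then show that there are no other dense finite orbits in positive genus.

\subsection{The hyperelliptic involution}\label{secHyp}
Let $\Delta_j=\langle s_1,\dots,s_j\mid s_i^2=1\rangle$. This is the orbifold fundamental group of a once-punctured sphere with $j$ cone points of order two. For $j=3,4$, the even words form the fundamental group of a torus with $j-2$ punctures. Standard generators are
\[\alpha_1=s_1s_2,\qquad\beta_1=s_3s_2,\qquad\text{and, for }j=4,\qquad\gamma_2=(s_1s_2s_3s_4)^{-1},\quad\gamma_1=s_4\gamma_2s_4.\]
Thus $\rho^1_{\mathbf r}$ and $\rho^2_{\mathbf r}$ are the restrictions of the representations given by $(r_1,r_2,r_3)$ and $(r_1,r_2,r_3,1)$. Setting $s_4=1$ defines a surjection $q:\Lambda_{1,2}\to\Delta_3$.

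Every element of order two in $\PGL$ lifts to a unique reflection. If a representation $\Delta_3\to\PGL$ has Zariski dense image, then each $s_i$ has image of order two, since two involutions generate a solvable group.

\begin{lem}[Braid orbits]\label{lembraid}
If $[\mathbf r]$ has finite $B_3$-orbit, then $\rho^1_{\mathbf r}$ and $\rho^2_{\mathbf r}$ have finite orbit. Conversely, if $\rho^m_{\mathbf r}$ is dense and $\bar\rho^m_{\mathbf r}$ has finite orbit, then $[\mathbf r]$ has finite $B_3$-orbit.
\end{lem}
\begin{proof}
The half-twists in $B_j$ lift to Dehn twists that generate $\Gamma_{1,j-2}$; see \cite[Ch.~4 and 9]{FM}. The $B_4$-orbit of $(r_1,r_2,r_3,1)$ is obtained by inserting $1$ into the triples of the $B_3$-orbit of $\mathbf r$. This proves the first claim. For the converse, restriction to the one-holed torus reduces us to $m=1$. A dense subgroup has trivial centralizer in $\PGL$. So $\bar\rho^1_{\mathbf r}$ determines its extension to $\Delta_3$, and therefore $\mathbf r$.
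\end{proof}

\subsection{Dense finite orbits}
\begin{thmA1}
Let $g,n>0$, and let $\rho\in\Hom(\Lambda_{g,n},\SL)$ be dense with finite orbit. If $g=1$, assume that all punctures are essential. Then $g=1$, $n\leq2$, and $[\bar\rho]\in\Gamma_{1,n}\cdot[\bar\rho^n_{\mathbf r}]$ for a triple of reflections $\mathbf r$ whose class has finite $B_3$-orbit.
\end{thmA1}
\begin{proof}
Extend $\rho$ to $\varrho\in\cU$ as in Section~\ref{secSetup}. By Lemma~\ref{lembraid}, it suffices to find $\mathbf r$. In the first two steps we assume $\varrho\in\cQ$. The conclusion is invariant under $\Aut(\C)$ and under duality. By Propositions~\ref{propvhs} and~\ref{proptype}, we then have $g=1$, and we may assume that $\varrho$ has type $(1,2)$. Let $L_*$ be the top Hodge bundle, and let $W=W_0$ and $A$ be as in Proposition~\ref{proptype}.

\emph{First step: one puncture.}
Let $D=\{p\}$. The non-zero map $\theta:T_X(-p)\to A$ between line bundles of degree $-1$ is an isomorphism. The induced map $T_sS\otimes\cO_X\to W/A\simeq\cO_X$ is non-zero, because \eqref{eqT} does not split. So $\theta:\cT\to W$ is an isomorphism.

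The elliptic involution $\iota$ fixing $p$ extends to $\cX$ over $S$, so it acts on $\cT$. Near $p$ it reads $(z,s)\mapsto(-z,s)$, and it fixes $z\partial_z$ and $\partial_s$. It thus acts trivially on the fibre $\cT_p\simeq W_p$ and preserves the parabolic structure $W_*$. The Higgs bundle of $\rho$ is $L_*\otimes(\cO_X\oplus W_*)$, and its Higgs field is the inclusion $T_X(-p)\subset\cT$. Its pull-back by $\iota$ is therefore its twist by a line bundle of degree zero. By Simpson's correspondence \cite{Sim90},
\begin{equation}\label{eqiota}
[\iota^*\bar\rho]=[\bar\rho].
\end{equation}
On $\Lambda_{1,1}\subset\Delta_3$, the involution $\iota$ acts as conjugation by $s_2$. Since $\bar\rho$ has trivial centralizer, \eqref{eqiota} implies that $\bar\rho$ extends to $\Delta_3$. So $\bar\rho=\bar\rho^1_{\mathbf r}$ for some $\mathbf r$.

\emph{Second step: at least two punctures.}
Here $\Omega$ is the ball of dimension two, and $dP=\theta$. Near a point where $P$ is an immersion on the fibre, write the image of the fibre over $s$ as a graph $y=\Phi(x,s)$. For $w\in T_sS$, the derivative $\partial_w\Phi(\cdot,s)$ represents the image of $w$ in $H^0(X_s,W/A)\simeq\C$. So these functions span a space of dimension at most one. If $\Phi$ does not depend on $s$, a whole ball in $S$ is stationary. Otherwise there is an $x_1$ such that $\Phi(x_1,\cdot)$ is a submersion on a smaller ball, and its level sets are stationary. In both cases, each point of an open subset of $S$ lies on a stationary submanifold of dimension at least $n-1$.

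Consider the pointed curves admitting a finite map to $\PP^1$ that sends the punctures into $\{0,1,\infty\}$ and has at most $n-1$ further branch values. They form a countable union of families of dimension at most $n-1$, whereas $\dim S=n$. Choose a stationary $S'$ as above through a point outside this union, and apply Lemma~\ref{lemcount}. We get $C=\PP^1$, and our choice excludes $k=3$. By \eqref{eqhyp}, we have $k\geq4$.

As $n\geq2$, the inequalities \eqref{eqcount} force $k=4$ and $n=2$. They also force $(m_c-2)a_c=0$ and $d-2a_c=n_c$ for all $c\in Z$. By \eqref{eqhyp}, some $c_0\in Z$ has $m_{c_0}\geq3$. Then $a_{c_0}=0$ and $d=n_{c_0}\leq2$. Since $g=1$, we get $d=2$, and both punctures lie over $c_0$. The three other points of $Z$ have $a_c=1$ and $m_c=2$, so they are branch points. At the fourth branch point, $\sigma$ has trivial monodromy. This is the double cover of Section~\ref{secHyp}. Hence, after a change of marking, $\bar\rho$ factors through $q$; that is, $\bar\rho=\bar\rho^2_{\mathbf r}$.

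\emph{Third step: from $\cQ$ to $\cU$.}
By Lemma~\ref{lemdens}, the set $\cQ$ is non-empty, so $g=1$ and $n\leq2$. For $n=1$, condition \eqref{eqiota} means that $\iota^*\rho$ has the same character as one of the finitely many twists of $\rho$ by $\Hom(\Lambda,\mu_3)$. This is a closed condition, so it holds on all of $\cU$.

For $n=2$, let $\Xi$ be the closed set of those $\rho$ for which $\bar\rho$ factors through $q$. The restrictions to $\Lambda$ of the elements of $\cQ$ lie in $\Gamma_{1,2}\cdot\Xi$. Their classes are fixed by the finite index subgroup $\Gamma'$, so they lie in finitely many translates of $\Xi$. By density, the same holds for $\cU$.
\end{proof}

\section{Monomial representations}
We now treat representations induced from a character. The problem is to find the cohomology classes on a triple cover that extend to the versal family.

\subsection{Triple covers of genus two}
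\begin{lem}\label{lemf}
Let $\varphi:Y\to X$ be a triple cover of an elliptic curve with exactly two branch points $p_1,p_2$, both simple. Write $\varphi^*p_i=2v_i+w_i$. Then $v_1+v_2-w_1-w_2$ is the divisor of a function $f$, and $df/f$ has trace zero.
\end{lem}
\begin{proof}
The curve $Y$ has genus two. Let $j$ be its hyperelliptic involution. The divisors $y+j(y)$ are linearly equivalent, so $\varphi(y)+\varphi(j(y))$ is constant for the group law of $X$. Hence $j$ descends to an involution of $X$. The divisor $v_1+v_2$ of $\varphi^*dz$ is canonical, so $j(v_1)=v_2$. Therefore $j(w_1)=w_2$, and $w_1+w_2$ is canonical as well. The norm of $f$ has divisor zero, so it is constant.
\end{proof}

\subsection{Monomial finite orbits}
\begin{thmA2}
Let $g,n>0$, and let $\rho\in\Hom(\Lambda_{g,n},\GL)$ be irreducible. Assume that $\det\rho$ has finite image.
\begin{itemize}
\item If $\rho$ is as in Theorem~\ref{thA}(\ref{c2}), then it has finite orbit.
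\item Suppose that $\rho$ has finite orbit, and that the identity component of the Zariski closure of the image of $\bar\rho$ is a non-trivial torus. Then $\rho$ is as in Theorem~\ref{thA}(\ref{c2}).
\end{itemize}
\end{thmA2}
\begin{proof}
A finite index subgroup of $\Gamma_{g,n}$ lifts to $Y$ and fixes all punctures of $Y^\circ$. In case (b), it fixes the class of $df/f$, which varies continuously with the complex structure. In case (a), the curve $Y$ is a torus, so classes of trace zero in $H^1(Y^\circ,\Z)$ are determined by their residues, and they are all fixed. Since $\det\rho$ has finite image, a power of $\lambda$ lies in the subtorus of characters defined by these classes. In both cases a power of $\lambda$ is fixed. A character has finitely many roots of given order, so $\rho$ has finite orbit.

For the second assertion, extend $\rho$ to $\varrho$. By Clifford's theorem, the torus has three weight lines, which $\rho$ permutes transitively. They are also permuted by $\varrho$. So $\varrho$ is induced from a character of an \'etale triple cover $\cY^\circ\to\cX^\circ$. On a fibre we obtain $\varphi:Y\to X$ and a character $\lambda$ of infinite order.

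Let $I\subset H^1(Y^\circ,\Q)$ be the space of classes of trace zero that extend to $\cY^\circ$. The extension of $\lambda$ has finitely generated image, and $\det\rho$ has finite image. Hence a power of $\lambda$ lies in the subtorus of characters defined by $I$. In particular $I\neq0$.

By \cite{Del}, the space $I$ is a mixed Hodge substructure, and $F^1I_\C\neq0$ consists of restrictions of logarithmic forms on $\cY^\circ$. Let $W=\ker(\Tr:\varphi_*\cO_Y\to\cO_X)$, so that $h^0(W)=0$. Logarithmic vector fields on $\cX$ lift to logarithmic vector fields on the cover. So each $\omega\in F^1I_\C$ extends to a morphism $\cT\to W$, on every fibre. Lemma~\ref{lemKS} gives
\begin{equation}\label{eqtr}
\Tr(\omega\eta)=0\quad\text{for every holomorphic form $\eta$ of trace zero on $Y$.}
\end{equation}
Take $\omega\neq0$, spanning a line subbundle $A\subset W$. There is a non-zero map $\varphi^*A\to\cO_Y$, so $\deg A\leq0$.

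\emph{First case: $\varphi$ is unramified.}
Then $\deg W=0$ and $W\simeq W^\vee$. Suppose $g\geq2$. Lemma~\ref{lemKS}(b) gives $h^0(W/A)\geq\deg(W/A)+1\geq1$, so $W/A\simeq\cO_X$. This contradicts $h^0(W^\vee)=0$. Hence $g=1$, and we are in case (a).

\emph{Second case: $\varphi$ is ramified.}
Then $\deg W<0$. If $\deg A=0$, then $A$ is a non-trivial line bundle trivialized by $\varphi$. So $\varphi$ factors through a non-trivial \'etale cover, which is impossible in degree three. Thus $\deg A<0$, and Lemma~\ref{lemKS}(c) gives $g=1$ and $\deg W=\deg A=-1$. The curve $Y$ has genus two, and $\varphi$ has either one point of total ramification or two simple branch points. A cyclic triple cover has neither kind of branching, so the monodromy group is $\mathfrak S_3$.

Let $\eta$ span the holomorphic forms of trace zero on $Y$. Its three values over a general $x\in X$ define a line $\ell(x)$ in $V=\{x_1+x_2+x_3=0\}$. This line is not locally constant in $x$, since $\mathfrak S_3$ acts irreducibly on $V$. In particular it is not always isotropic, so $\Tr(\eta^2)\neq0$. By \eqref{eqtr}, the space $I_\C$ contains no non-zero holomorphic form. Hence $I$ is pure of type $(1,1)$, and $I_\C=F^1I_\C$ consists of forms determined by their residues.

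Let $p$ be a puncture that is not a branch point. The residues of $\omega\in I_\C$ over $p$ form a vector of $V$, which is locally constant on $S$. By \eqref{eqtr}, this vector is orthogonal to $\ell(p)$. We can move $p$ while keeping $\varphi$ fixed, so the vector is zero. At a point of total ramification the residue is also zero, as $\omega$ has trace zero. Since $I\neq0$, there are two simple branch points $p_1,p_2$. By \eqref{eqtr}, the bundle $A$ is the kernel of $\eta$, so it does not depend on $\omega$. Thus $I_\C\subset H^0(A\otimes K(p_1+p_2))$, a space of dimension one.

After an \'etale base change, the function $f$ of Lemma~\ref{lemf} extends to a unit on $\cY^\circ$. This operation can only enlarge $I$, and the bound above still holds. So $I$ is spanned by the class of $df/f$, and we are in case (b).
\end{proof}

\section{Proofs of the main theorems}

\subsection{Proof of Theorem \ref{thA}}
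We may assume $n>0$. Indeed, adding a puncture with trivial monodromy affects neither the image nor the finiteness of the orbit.

For $g>0$, a character has finite orbit if and only if it has finite image \cite[Th.~B]{CH}. A projective representation has only finitely many lifts whose determinant has a given finite order. Hence $\rho$ has finite orbit if and only if $\det\rho$ has finite image and $\bar\rho$ has finite orbit. The latter property is unchanged when inessential punctures are filled in. So conditions (\ref{c1}), (\ref{c2}) and (\ref{c3}) are sufficient: the first one clearly, the others by Theorem~A2 and Lemma~\ref{lembraid}.

Conversely, assume that $\rho$ has finite orbit. Let $G$ be the Zariski closure of the image of $\bar\rho$. By Clifford's theorem, its identity component is trivial, a torus, $\mathrm{PGL}_2\C$ embedded by the symmetric square, or $\PGL$.
\begin{itemize}
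\item If it is trivial, we are in case (\ref{c1}).
\item If it is a non-trivial torus, Theorem~A2 gives case (\ref{c2}).
\item The subgroup $\mathrm{PGL}_2\C$ is its own normalizer, and $\Lambda_{g,n}$ is free. So the third possibility would give a Zariski dense representation in $\mathrm{SL}_2\C$ with finite orbit. By \cite{BGMW}, there is none for $g>0$.
\item Let $G=\PGL$. If $g=1$, fill in the inessential punctures; at least one puncture remains, since $G$ is not abelian. Lift $\bar\rho$ to $\SL$. Theorem~A1 gives case (\ref{c3}).\qed
\end{itemize}

\subsection{Proof of Theorem \ref{thB}}
By Theorem~\ref{thA}, we have $g\leq1$. Choose a family as in Section~\ref{secSetup} containing $(X,D)$, and extend $\rho$ to $\varrho\in\cU$. The last assertion of the theorem follows from Lemma~\ref{lemdens}. Now let $\varrho\in\cQ$. The traces are integral by Proposition~\ref{propint}, and all conjugates of $\varrho$ underlie variations of Hodge structure by Proposition~\ref{propvhs}. As in \cite{LS}, there are two cases.

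\emph{First case: some conjugate has type $(1,1,1)$.}
Then $g=0$, by Proposition~\ref{proptype}. The relation $\theta\wedge\theta=0$ shows that the two components of $\theta$ are proportional, so the period map has rank one. Hence a small ball around the given point of $S$ is stationary. It has dimension $n-3$, so Proposition~\ref{propfact} and Lemma~\ref{lemcount} apply. Since $n\geq4$, the inequalities \eqref{eqcount} exclude $k\geq4$, so $k=3$. If all $m_c$ were at least $3$, then \eqref{eqdeg} and \eqref{eqcount} would give
\[\textstyle n\leq\sum_{c\in Z}(d-3a_c)\leq3d-3(d-1)=3.\]
So some $m_c$ equals $2$.

Thus $\sigma$ lifts to an irreducible rank three local system on the thrice-punctured sphere in which one local monodromy is a reflection. Such a local system is hypergeometric \cite{BH}. Each point of $Z$ has $m_c<\infty$ or lies below a puncture, so the lift can be chosen with quasi-unipotent local monodromy. It is then of geometric origin \cite{Katz}. These properties are preserved by $\Aut(\C)$. On a Zariski open subset of $X$, the local system $\rho$ differs from the pull-back of this lift by a character of finite order. This gives the second alternative of the theorem.

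\emph{Second case: every conjugate has at most two Hodge bundles.}
We follow Simpson's construction \cite{Sim92,CS}. Let $F$ be the trace field of $\rho$. The $\Q$-span $M$ of $\rho(\Lambda)$ is a central simple $F$-algebra of degree three. By integrality, the $\Z$-span of $\rho(\Lambda)$ is a lattice in $M$. Left multiplication makes it a local system on $X^\circ$, with
\[M\otimes_\Q\C\simeq\bigoplus_{\tau:F\to\C}\rho^\tau\otimes\C^3.\]
Each $\rho^\tau$ preserves the Hermitian form $h_\tau$ that polarizes it, so its complex conjugate is its dual. A dense representation is not self-dual, so no $\tau$ is real. For each pair $\{\tau,\bar\tau\}$, place the Hodge bundles of $\rho^\tau\otimes\C^3$ in bidegrees $(1,0)$ and $(0,1)$, and give the summand of $\bar\tau$ the conjugate structure. This defines an integral variation of Hodge structure of weight one.

It remains to polarize it. Taking adjoints for $h_\tau$ shows that $\rho(\gamma)\mapsto\rho(\gamma)^{-1}$ extends to an involution $*$ of $M$. For $a\in M$ with $a^*=-a$, the form $(x,y)\mapsto\Tr_{M/\Q}(ax^*y)$ is alternating and $\Lambda$-invariant. When $a$ ranges over such elements of $M\otimes\R$, we obtain the imaginary parts of all forms $\bigoplus h_\tau\otimes k_\tau$, with one Hermitian form $k_\tau$ on $\C^3$ for each pair. Such a form is a polarization when each $k_\tau$ is definite of the appropriate sign. This condition is open and non-empty, so it holds for some $a\in M$. A polarized integral variation of types $(1,0)$ and $(0,1)$ on $X^\circ$ is the first cohomology of an abelian scheme \cite[\S4.4]{Del}. This gives the first alternative.\qed

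\end{document}
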